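\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\jx}{\langle X\rangle}
\newcommand{\n}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[Three-dimensional cavity flows past bluff obstacles]{Three-dimensional cavity flows past bluff obstacles without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct steady infinite cavity flows of an ideal fluid past prescribed bluff obstacles in $\R^3$ that have no symmetry. The obstacles fill an open set of surfaces analytic in the azimuthal angle. The closure of this set contains the circular disk, and every other nose of revolution with a monotone cavity flow satisfying Brillouin's condition. The free surface leaves the edge tangentially and stays within $O(x^\eps)$ of an axially symmetric cavity of radius $x^{1/2+o(1)}$. Near a given nose, the only possible obstruction is a resonance in finitely many azimuthal modes. We prove that resonance is exceptional, although we do not exclude it for the exact disk.
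\end{abstract}
\maketitle
2020 {\bf MSC.} 76B10, 35R35, 35B40, 35J25.

\section{Introduction}
A liquid streaming rapidly past a body separates from its edge and leaves a long cavity at constant pressure. Helmholtz \cite{H} and Kirchhoff \cite{K} modeled this by a potential flow with a free surface on which the speed is constant. Existence for a prescribed obstacle was proved by Leray \cite{Le} in the plane and by Garabedian-Lewy-Schiffer \cite{GLS} for bodies of revolution. Caffarelli-Friedman \cite{CF} and Alt-Caffarelli-Friedman \cite{ACF} later built a variational theory of the axially symmetric problem, which includes subsonic gases.

Recent work concerns the shape of the cavity far downstream. Levinson \cite{Lev} predicted the radius $x^{1/2}(\log x)^{-1/4}$ for an axially symmetric cavity, and Li-Lin-Weiss-Xie \cite{LLWX} proved this up to a factor $(\log x)^{\pm\eps}$. By a blow-down analysis, Zhang \cite{Z} obtained the rate $x^{1/2\pm\eps}$ for symmetric planar flows that are compressible and rotational.

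All these flows depend on two variables. Garabedian \cite{G} observed in 1956 that the theory in space hardly went beyond axial symmetry, and the non-symmetric problem is still named as a goal in \cite{LLWX}. The difficulty is structural. Without symmetry there is no stream function having the free surface as a level set, so the comparison and minimization methods are lost. Moreover, the linearized problem is not elliptic. We know of no existence theorem for an infinite cavity behind a prescribed bluff obstacle in $\R^3$ that is not a body of revolution. In this paper we prove one, for an open set of obstacles, and we determine the growth of the cavities.

\subsection{Problem formulation}
Write $X=(x,y)\in\R\times\R^2$, let $(r,\theta)$ be polar coordinates for $y$, and let $e_1$ be the direction of the $x$-axis. An \emph{obstacle} is a $C^1$ embedding $Z$ of the closed unit disk $\mathbb D$ into $\R^3$. Its image $\Ob$ is the wetted surface, and $Z(\partial\mathbb D)$ is the \emph{edge}.

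\begin{definition}\label{def:flow}
A \emph{cavity flow} past $Z$ consists of a domain $\Omega$, bounded by a properly embedded $C^1$ plane $\Sigma\supset\Ob$, and a function $\phi\in C^1(\overline\Omega)$ such that
\begin{equation}\label{main}
\left\{\begin{aligned}
&\Delta\phi=0&&\text{in }\Omega,\\
&\partial_\nu\phi=0&&\text{on }\Sigma,\\
&|\nabla\phi|=1&&\text{on }\Gamma:=\Sigma\setminus\Ob,\\
&\nabla\phi\to e_1&&\text{as }|X|\to\infty.
\end{aligned}\right.
\end{equation}
Here $\nu$ is the unit normal pointing into the fluid.
\end{definition}
The regularity required across the edge is the classical smooth fit condition.

\begin{definition}\label{def:ref}
An axially symmetric cavity flow is a \emph{reference flow} if the following hold.
\begin{itemize}
\item[(A1)] $\Sigma$ is the graph $x=f(y)$ of a radial $C^1$ function, with the fluid on its upstream side. The obstacle is $Z(y)=(f(r_0y),r_0y)$, and $Z\in C^{1,1/3}(\mathbb D)$.
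\item[(A2)] $|\nabla\phi|\le1$ in $\Omega$.
\end{itemize}
\end{definition}
Assumption (A2) is Brillouin's condition that the pressure be smallest in the cavity. Nothing is assumed to be small or slender. The basic example is the flow past a circular disk, which exists by \cite{GLS,CF}; see also \cite[Chapter 3]{F}. It satisfies (A2) because $|\nabla\phi|^2$ is subharmonic and has zero normal derivative on a flat plate. Its cavity is therefore convex, and (A1) holds.

For a reference flow, let $s$ be arc length along the meridian of $\Sigma$, with $\Gamma=\{s>0\}$. A prime on a function on $\Sigma$ means $\partial_s$. The unit tangent is $(\cos\vartheta,\sin\vartheta)$ in the $(x,r)$-plane, with $0<\vartheta<\pi$, and the curvature is $\kappa=-\vartheta'$. Far downstream we write $\Gamma$ as $r=R(x)$. We shall see that $R(x)=x^{1/2+o(1)}$.

For $t\ge0$ put $Z_t(y)=(f(r_ty),r_ty)$, where $r_t$ is the radius at $s=t$. This is the obstacle $Z$ with a \emph{rim} of width $t$ attached along the free surface. The same pair $(\Omega,\phi)$ is a reference flow past $Z_t$ (Lemma \ref{lem:reg}).

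Finally, for $\sigma_0>0$ let $\mathcal D_{\sigma_0}$ be the Banach space of maps $\widetilde Z:\mathbb D\to\R^3$ with
\[
\sum_{k\in\mathbb Z}e^{\sigma_0|k|}\|\widetilde Z^{(k)}\|_{C^{1,1/4}(\mathbb D)}<\infty,
\]
where $\widetilde Z^{(k)}$ is the $k$-th term of the Fourier series in $\theta$. Every real analytic map lies in one of these spaces. Every affine image of $Z_t$ lies in all of them.

\subsection{Main results}
\begin{theorem}\label{thm:main}
Let $(\Omega,\phi)$ be a reference flow past $Z$. For all $t\ge0$ outside a countable set, and all $\sigma_0,\eps>0$, there is a neighborhood of $Z_t$ in $\mathcal D_{\sigma_0}$ in which every obstacle carries a cavity flow. This flow is of class $C^{1,1/4}$ up to the edge. For some $\lambda$ close to $1$, its free surface satisfies
\begin{equation}\label{growth}
r=\lambda R(x/\lambda)+O(x^\eps)\quad\text{as }x\to\infty,\text{ uniformly in }\theta.
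\end{equation}
In particular, \eqref{main} is solvable on an open subset of $\mathcal D_{\sigma_0}$ whose closure contains the obstacle of every reference flow.
\end{theorem}

The exceptional set comes from the linearization of \eqref{main}. If $w$ is the perturbation of the potential and $N/r$ is the normal displacement of $\Gamma$, it reads
\begin{equation}\label{hom}
\Delta w=0,\qquad w_\nu=0\text{ on }\Ob,\qquad rw_\nu=N',\ \ w'=\frac\kappa rN\text{ on }\Gamma,\qquad N|_{s=0}=0.
\end{equation}
We call an integer $k\ge1$ \emph{resonant} for $Z$ if \eqref{hom} has a nonzero solution proportional to $e^{ik\theta}$ with $w\in C^1(\overline\Omega)$, $w=O(|X|^{-1/4})$ and $N'=O(s^{-1/4})$. The second result needs no rim.

\begin{theorem}\label{thm:second}
Let $(\Omega,\phi)$ be any reference flow past $Z$, and let $\sigma_0,\eps>0$.
\begin{itemize}
\item[(a)] Only finitely many integers are resonant.
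\item[(b)] Suppose that no multiple of $m\ge1$ is resonant. Then every obstacle near $Z$ in $\mathcal D_{\sigma_0}$ that commutes with the rotation by $2\pi/m$ carries a cavity flow satisfying \eqref{growth}.
\item[(c)] Either every obstacle near $Z$ in $\mathcal D_{\sigma_0}$ carries a cavity flow satisfying \eqref{growth}, or the reference flow is a limit of cavity flows past $Z$ itself that are not axially symmetric.
\end{itemize}
\end{theorem}

\begin{corollary}
\begin{itemize}
\item[(i)] For all but countably many $t$, the circular disk with a rim of width $t$ carries a cavity flow at every small angle of incidence. So do its images under all linear maps near the identity.
\item[(ii)] For every large $m$, the flat plate $\{x=0,\ r\le1+a\cos m\theta\}$ carries a cavity flow when $|a|$ is small enough.
\item[(iii)] The exact circular disk carries cavity flows that are not axially symmetric, at arbitrarily small (possibly zero) incidence.
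\end{itemize}
\end{corollary}

\begin{remark}
In Theorem \ref{thm:main} and Theorem \ref{thm:second}(b), the flow is locally unique in the function space used in the proof, and it depends analytically on the obstacle.
\end{remark}
\begin{remark}
We have not proved that the exact disk has no resonant mode. For the tilted disk without a rim we therefore have only the alternative (c). We also treat only incompressible irrotational flow, and analyticity in $\theta$ is essential to the method.
\end{remark}

\subsection{Key ideas}
With frozen coefficients, \eqref{hom} has the symbol $\xi_1^2-\kappa|\xi|$, where $\xi_1$ is dual to $s$. This is the symbol of Kelvin's ship waves. Its zero set is unbounded, which for periodic gravity waves leads to the small divisors of Iooss-Plotnikov \cite{IP}. We work with functions analytic in $\theta$ whose radius of analyticity decreases downstream, as in the work of Ovsyannikov \cite{O} and Kano-Nishida \cite{KN} on unsteady waves. In such spaces no derivative is lost. However, \eqref{main} is not an evolution in $s$, and three further points are needed.

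First, the value of $w$ at the edge is unknown. Smooth fit determines it, and Hopf's lemma turns smooth fit into a contraction estimate uniform in $k$.

Second, only a finite amount of analyticity can be spent on an infinite cavity. In mode $k$ we use its decrease only for $s\lesssim k^{100}$. Further downstream the cavity is so slender that \eqref{hom} reduces to a damped oscillator, with damping independent of $k$. This reduction is a rigorous form of Logvinovich's principle of independent cross-sections \cite{Lo}, and the oscillator is the cylindrical analogue of Plesset's equation \cite{P}.

Third, attaching a rim changes the linearized problem analytically while leaving the flow unchanged. We show that a long rim removes any given resonance, so almost every rim does.

\subsection{Organization of this paper}
\begin{itemize}
\item Section \ref{sec:ref} describes reference flows at the edge and at infinity.
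\item Section \ref{sec:lin} contains the linear estimates.
\item Section \ref{sec:res} studies the kernel of the linearized problem.
\item Section \ref{sec:ex} proves the main theorems.
\end{itemize}
The oscillator, the local elliptic estimates and the nonlinear terms are treated in Appendices \ref{app:ode}, \ref{app:ell} and \ref{app:non}.

\section{Basic properties of reference flows}\label{sec:ref}
From now on a reference flow is fixed, and constants may depend on it. We use freely the Schauder and De Giorgi estimates \cite{GT}, and Hopf's lemma in $C^{1,\gamma}$ domains.

\subsection{Stream functions}
An axially symmetric harmonic function $v$ has a stream function $\Psi$, defined by $\Psi_r=rv_x$, $\Psi_x=-rv_r$ and $\Psi=0$ on the axis. It solves $\Psi_{xx}+\Psi_{rr}-\Psi_r/r=0$. The stream function of $v_x$ is $-rv_r$. Since $\nu=(-\sin\vartheta,\cos\vartheta)$, along $\Sigma$ we have
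\begin{equation}\label{conj}
\Psi'=-rv_\nu,\qquad\Psi_\nu=rv',\qquad(rv_r)'=r\partial_\nu v_x.
\end{equation}

\begin{lemma}\label{lem:PL}
Let $\Psi\in C(\overline\Omega)$ be a stream function with $\Psi\ge0$ on $\Sigma$ and $\liminf_{|X|\to\infty}\Psi_r/r\ge0$. Then $\Psi\ge0$.
\end{lemma}
\begin{proof}
For $\eps>0$, the solution $\Psi+\eps r^2$ increases with $r$ outside a bounded set. A negative infimum would thus be attained at an interior point, which is impossible.
\end{proof}

The lemma applies to the stream function $\psi$ of $\phi$. Hence $\nabla\phi=|\nabla\phi|(\cos\vartheta,\sin\vartheta)$ on $\Sigma$, and $\vartheta\to0$ as $s\to\infty$. The maximum principle for $\phi_{y_1}$ in $\{y_1>0\}$ then gives $\phi_r\ge0$.

\subsection{Regularity}
\begin{lemma}\label{lem:reg}
$\Sigma$ and $\phi$ are locally $C^{1,1/3}$, and are real analytic up to $\Gamma$. With $d=\dist(X,\Ob)$, on bounded sets we have
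\begin{equation}\label{edge}
|\nabla^{j+1}\phi|\le Cd^{1/3-j},\qquad|\kappa^{(j-1)}|\le Cs^{1/3-j}\qquad(j=1,2).
\end{equation}
For large $x$ and $R\le r\le3R$, we have $|\nabla^{j+1}\phi|\le C_jR^{-j}$ for all $j$.
\end{lemma}
\begin{proof}
Near $\Gamma$, the function $\psi$ solves a planar one-phase problem with $|\nabla\psi|=r$ on a $C^1$ free boundary. Flat free boundaries are $C^{1,\gamma}$ \cite{D}, and the hodograph transform gives analyticity and estimates of all orders \cite{KiN}. Since $\nabla\phi\to e_1$, these estimates are uniform at scale $R$ for large $x$. On $\Ob$, away from the edge, Schauder theory applies.

Near the edge put $z=x+ir$ and $H=\log(\phi_x-i\phi_r)$. Then $H$ is continuous and $\partial_{\bar z}H$ is bounded. Also $\operatorname{Re}H=0$ on $\Gamma$ and $\operatorname{Im}H=-\vartheta$ on $\Sigma$. Let $z(\varpi)$ map an upper half-disk conformally onto a one-sided neighborhood of the edge, sending the positive axis to $\Gamma$. As the boundary is $C^1$, $z_\varpi$ lies in every $L^p$ with $p<\infty$, and $z$ and its inverse are H\"older with every exponent below $1$ \cite[Chapter 3]{Po}. Subtract from $H$ the Cauchy transform of $\partial_{\bar\varpi}H$, and apply Lemma \ref{lem:flat} to the real part of a primitive of the difference. The coefficient $K$ vanishes because $H$ is bounded, so $H$ is H\"older continuous. By Kellogg's theorem $z$ is then bi-Lipschitz, and the same argument gives $H\in C^{1/3}$.

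Thus $\nabla\phi$ is within $Cd^{1/3}$ of a constant in the rescaled $C^{1/3}$ norm on $B(X,d/2)$. Schauder estimates, applied after the hodograph transform if the ball meets $\Gamma$, give \eqref{edge}.
\end{proof}

By (A2) and Hopf's lemma, $\kappa=-\partial_\nu|\nabla\phi|>0$ on $\Gamma$. So $R$ is increasing and concave, and $R(x)=o(x)$.

We now fix local norms. Let $\alpha=1/4$, $\jx=(1+|X|^2)^{1/2}$, and
\[
\ell(X)=1+\dist(X,\R_+e_1),\qquad\ell_k=\frac{c_0\ell}{1+|k|}.
\]
On $\Gamma$ we have $\ell\approx r$ and $\jx\approx1+s$. We take $c_0$ so small that $10\ell_0\le r$ on $\Gamma$, and that in balls of radius $10\ell_0$ the surface $\Sigma$ is, after rescaling, a uniformly $C^{1,1/3}$ graph. For $v$ defined on $\overline\Omega$ or on part of $\Sigma$, put
\[
|v|_k(X)=\sup_B|v|+\ell_k(X)^\alpha[v]_{C^\alpha(B)},
\]
where $B$ is the part of $B(X,\ell_k(X))$ on which $v$ is defined.

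\subsection{Blow-down analysis}
Write $v\prec x^a$ if $|\nabla^jv|\le C_{j,\eps}x^{a+\eps}R^{-j}$ for all $j$, all $\eps>0$ and large $x$. The bound is understood on $\Gamma$ or in $\{R\le r\le2R\}$, according to where $v$ is defined.

\begin{lemma}\label{lem:far}
We have $\nabla\phi-e_1\prec x^{-1/2}$ and $\kappa\prec x^{-3/2}$. As $s\to\infty$,
\begin{equation}\label{far}
\frac xR\frac{dR}{dx}\to\frac12,\qquad s^2\frac\kappa r\to\frac14,\qquad s\Big(\log\frac\kappa r\Big)'\to-2.
\end{equation}
Moreover, $\nabla(X\cdot\nabla\phi-\phi)\to0$ as $|X|\to\infty$ in $\Omega$.
\end{lemma}
Finer bounds on $R$ itself are proved in \cite{LLWX} for another class of noses. We need derivatives of $R$, so we argue directly. As in \cite{Z}, the exponent comes from classifying blow-down limits.

\begin{proof}
Let $g=1-\phi_x$. It is positive and harmonic, and its stream function is $r\phi_r$. Put $\bar g(t)=g(-te_1)$ for large $t$. The domains $\Omega/t$ converge to $\Omega_\infty=\R^3\setminus[0,\infty)e_1$. For compact $E\subset\Omega_\infty$, Harnack's inequality gives $g\approx\bar g(t)$ and $r\phi_r\le Ct\bar g(t)$ on $tE$.

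We shall use twice the following fact.
\begin{itemize}
\item[$(*)$] Let $v$ be harmonic in $\Omega\cap\{t/2<|X|<2t\}$. Suppose that $|v|\le M$ on $\Gamma$ and $|v|\le M(t/\dist(X,\Sigma))^n$ inside. Then $|v|\le C_nM$ on $|X|=t$.
\end{itemize}
Indeed, $(|v|-M)_+$ extended by zero is subharmonic. The local maximum principle \cite[Theorem 9.20]{GT} with exponent $1/(2n)$ gives the bound.

\textbf{Step 1: An upper bound.} Let $L=t/4$. In $\{|x-3L|<L,\ r<L\}$, the function $1-(x-3L)^2/L^2-2r/L$ is a subsolution of the stream function equation, and it is nonpositive on the top and sides. On the part of $\Gamma$ in this set, concavity gives $r\phi_r\ge c(R\vartheta)|_{x=t}$. Comparing at $(3L,L/4)$, we get $(R\vartheta)|_{x=t}\le Ct\bar g(t)$. Since $\vartheta\le CR/x$, it follows that $g=1-\cos\vartheta\le C\bar g(x)$ on $\Gamma$. Harnack chains and $(*)$ now yield
\begin{equation}\label{gbound}
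g(X)\le C\bar g(|X|)\quad\text{for large }|X|.
\end{equation}

\textbf{Step 2: Classification of limits.} By \eqref{gbound}, every subsequential limit of $g(tX)/\bar g(t)$ extends to a positive harmonic function on $\R^3\setminus\{0\}$. It therefore equals $1-b+b/|X|$ with $0\le b\le1$. So $p=-t\bar g_t/\bar g$ has its limit points in $[0,1]$ and satisfies $tp_t=-p(1-p)+o(1)$. Hence $p\to0$ or $p\to1$.

Suppose that $p\to0$. At the point $(x,r)=(t,t)$ we then have $g\sim\bar g(t)$ and $\phi_r=o(\bar g(t))$, while $\int^\infty\bar g=\infty$. The function $\phi(t,t)-\phi(t,R(t))$ is nonnegative because $\phi_r\ge0$. But its derivative is
\[
1-g+\phi_r-1/\cos\vartheta\le-\bar g/2
\]
for large $t$, a contradiction.

Thus $p\to1$ and $g(tX)/\bar g(t)\to1/|X|$. The function $\Pi=r^2/2-\psi$ has $\Pi_r=rg$ and $\Pi_x=r\phi_r$. Integrating from the upstream axis gives $\Pi(tX)/(t^2\bar g(t))\to|X|+x$ in $\Omega_\infty$. On the other hand, \eqref{gbound} gives $\Pi(t,\eps t)=R(t)^2/2+O(\eps^2t^2\bar g(t))$. Hence $R(t)^2\sim4t^2\bar g(t)$, and $R(at)/R(t)\to\sqrt a$ for all $a>0$. Concavity now gives the first limit in \eqref{far}. In particular $\vartheta\sim R/(2x)$ and $\bar g\sim\vartheta^2$.

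\textbf{Step 3: The curvature.} Interpolation with the bounds of Lemma \ref{lem:reg} gives $\vartheta\prec x^{-1/2}$. By \eqref{gbound} and Schauder estimates, $g\prec x^{-1}$. On $\Gamma$, \eqref{conj} gives
\[
g'=-\kappa\sin\vartheta,\qquad rg_\nu=r\kappa\cos\vartheta-\sin^2\vartheta.
\]
So $\kappa\prec x^{-3/2}$ and $g'\prec x^{-2}$. Lemma \ref{lem:slender} with $k=0$ and $M=C\vartheta^2$ shows that $rg_\nu=o(\vartheta^2)$. Thus $r\kappa\sim\vartheta^2$, which is the second limit.

\textbf{Step 4: The derivative of the curvature.} On $\Gamma$,
\[
g_x=-\kappa\sin2\vartheta+r^{-1}\sin^3\vartheta,\qquad rg_r=r\kappa\cos2\vartheta-\sin^2\vartheta\cos\vartheta.
\]
By $(*)$, $|g_x|\le C\bar g(|X|)/|X|$ for large $|X|$. Schauder estimates then give $g_x\prec x^{-2}$. Since $(rg_r)'=r\partial_\nu g_x$, we obtain $\kappa'\prec x^{-5/2}$, and so $(g_x)'\prec x^{-3}$. Lemma \ref{lem:slender}, applied to $g_x$, now gives $(rg_r)'=o(\vartheta^2/x)$. Therefore $(r\kappa)'\sim-2\kappa\vartheta\sim-r\kappa/x$. Together with $r'/r\sim1/(2x)$, this is the third limit.

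Integrating $\partial_r(r\phi_r)=rg_x$ from $\Gamma$ gives $\phi_r\prec x^{-1/2}$. Finally, $|\nabla^2\phi\,X|\le|x||\nabla g|+r|\nabla^2\phi|$. Both terms tend to zero, since $\ell|\nabla g|\le C|X|^{-1+\eps}$, $\ell\ge c|X|^{1/2-\eps}$ and $\ell|\nabla^2\phi|\to0$.
\end{proof}

\section{Linear estimates}\label{sec:lin}
Fix $\beta\in[1/4,1/2)$, $\iota=10^{-2}$ and $\delta=10^{-3}$. Choose a smooth, positive, axially symmetric function $\hat\sigma$ on $\overline\Omega$ that equals $1+\jx^{-\delta}$ outside a ball, with $\hat\sigma'<0$ on $\overline\Gamma$ and $\hat\sigma_\nu>0$ on $\Ob$. The last property is arranged by adding near $\Ob$ a large multiple of $f(y)-x$, which vanishes on $\Sigma$, and mollifying. Our radius of analyticity is $\sigma=\epsilon_0\hat\sigma$, where $\epsilon_0>0$ is any sufficiently small number. Then
\begin{equation}\label{sigma}
\jx|\nabla\sigma|\le C\epsilon_0,\qquad\sigma'\le-c\epsilon_0\jx^{-1-\delta}\text{ on }\Gamma,\qquad\sigma_\nu\ge c\epsilon_0\text{ on }\Ob.
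\end{equation}

A tensor field has \emph{mode $k$} if its pull-back by the rotation through any angle $a$ is $e^{ika}$ times itself. We identify a scalar of mode $k$ with its profile in $(x,r)$. The equations for profiles are real and even in $k$, so in proofs we take $k\ge0$ and real profiles. Set
\[
\|v\|_{k,a}=\sup_X\jx^{-a}e^{|k|\sigma(X)}|v|_k(X).
\]
Let $E_k$ be the space of pairs $U=(w,N)$ of mode $k$, with $w$ harmonic in $\Omega$, $N(0)=0$, and finite norm
\[
\|U\|_k=\|w\|_{k,-\beta}+\|\ell\nabla w\|_{k,-\beta}+\|w'\|_{k,-1-\beta}+\|N'\|_{k,-\beta}.
\]
The last two norms are taken on $\Gamma$. Define
\[
L_kU=(G_0,G_1,h):=\big(w_\nu|_{\Ob},\ rw_\nu-N',\ w'-\kappa N/r\big),
\]
with target norm $\|G_0\|_{k,0}+\|G_1\|_{k,-\beta}+\|h\|_{k,-1-\beta}$. The estimates \eqref{edge} imply
\begin{equation}\label{kN}
\|\kappa N\|_{C^{1/3}[0,1]}\le C\|N'\|_{L^\infty[0,1]},
\end{equation}
so $L_k$ is bounded by \eqref{far}. By \eqref{kN} and Lemma \ref{lem:edge}, $k\geq1$ is resonant exactly when $\ker L_k\ne0$ for $\beta=1/4$.

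\begin{theorem}\label{thm:fred}
$L_k$ is a Fredholm operator. Its index is $0$ if $k\neq0$ and $-1$ if $k=0$.
\end{theorem}
\begin{theorem}\label{thm:unif}
There are $k_0$ and $C$ such that, for all $|k|\ge k_0$ and $U\in E_k$,
\[
\|U\|_k+|k|\,\|N\|_{k,1-\beta+\iota}\le C\big(\|G_0\|_{k,0}+\|G_1\|_{k,-\beta-\iota}+\|h\|_{k,-1-\beta-\iota}\big).
\]
\end{theorem}
This estimate loses a small power of $\jx$ but no power of $k$. It proves Theorem \ref{thm:second}(a).

\subsection{The index}
\begin{proof}[Proof of Theorem \ref{thm:fred}]
For $0\le t\le1$, let $L^t$ be $L_k$ with its second component replaced by $t(rw_\nu+kw)-kw-N'$. Thus $L^1=L_k$.

\textbf{Step 1: An a priori estimate.} Let $P=\|U\|_k$ and $D=\|L^tU\|$. For large $s_1$, let $Q$ be the supremum of $|w|$ and $|N|$ over $|X|\le2s_1$. By Lemma \ref{lem:slender}, $|rw_\nu+kw|\le o(1)Ps^{-\beta}$ for $s\ge s_1$, where $o(1)\to0$ as $s_1\to\infty$. It follows that
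\[
|w|+|N|/\jx\le M\jx^{-\beta}\text{ on }\Gamma,\qquad M=CD+o(1)P+C(s_1)Q.
\]
For $k\ge1$ this is Lemma \ref{lem:ode}. For $k=0$, integrate $N'$ from $s_1$ and $w'$ from infinity. Since $\jx^{-\beta}$ is superharmonic, the bound on $w$ extends to $\Omega$. By \eqref{kN} and interpolation, $\|\kappa N/r\|_{k,-1-\beta}\le\eps P+C_\eps M$. Lemma \ref{lem:edge}(b) and the equation for $N'$ then give $P\le C(D+\eps P)+C_\eps M$. Choosing first $\eps$ and then $s_1$, we get $P\le C(D+Q)$.

The seminorm $Q$ is compact, so each $L^t$ has closed range and finite-dimensional kernel. The index is therefore independent of $t$ \cite[Theorem IV.5.17]{Ka}.

\textbf{Step 2: The index at $t=0$.} Let $\widetilde E$ be the space of triples $(G_0,v,N)$, where $v$ is a function on $\Gamma$ with $\|v\|_{k,-\beta}+\|v'\|_{k,-1-\beta}<\infty$, and $G_0,N$ are as before. There is a unique harmonic $w=O(\jx^{-\beta})$, locally in $H^1$, with $w=v$ on $\Gamma$ and $w_\nu=G_0$ on $\Ob$. To find it, extend $v$ to $\Sigma$ and solve the Dirichlet problem with the barrier $\jx^{-\beta}$. Then correct the Neumann data by the Lax-Milgram lemma; the correction is $O(\jx^{-1})$.

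By Lemma \ref{lem:edge}, $E_k$ is thereby identified with the kernel of a continuous functional $K$ on $\widetilde E$. This functional is not zero. Indeed, take $G_0=0$ and a nontrivial $v\ge0$ vanishing near the edge. If $K$ vanished, then $w>0$ would vanish at the edge together with its gradient, contrary to Hopf's lemma.

On $\widetilde E$ we have $L^0=(G_0,-kv-N',v'-\kappa N/r)$, an ordinary differential operator with locally integrable coefficients. For $k\ge1$, Lemma \ref{lem:ode} shows that it is onto and that its kernel is parametrized by $v(0)$. For $k=0$ it is bijective, since $v(\infty)=0$. Restriction to $E_k$ lowers the index by one.
\end{proof}

\subsection{Estimates uniform in the mode}
\begin{proof}[Proof of Theorem \ref{thm:unif}]
Let $\omega=e^{-k\sigma}\jx^{-\beta}$. Denote by $kD$ the sum of the three norms on the right-hand side, and put
\[
kP=\|N'\|_{k,-\beta},\qquad M=\sup_\Gamma|w|/\omega.
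\]
Throughout, $k$ is large depending on $\epsilon_0$.

\textbf{Step 1: Integration along streamlines.} By \eqref{sigma},
\[
\int_0^s\omega\le C\omega(s)\min\{s,k^{-1}\jx^{1+\delta}\}.
\]
We claim that
\begin{equation}\label{gain}
|N|_k\le CP\jx^{1+\delta}\omega,\qquad|\kappa N/r|_k\le CP\min\{k,k^{2/3}\jx^\delta\}\jx^{-1}\omega.
\end{equation}
The first bound is immediate, and so is the second for $s\ge1$, by \eqref{far}. For $s\le1$ we have $|N|\le CP\omega\min\{ks,1\}$. Then \eqref{edge} gives $|\kappa N|\le CPk^{2/3}\omega$ and $|(\kappa N)'|\le CPks^{-2/3}\omega$, which proves the claim.

\textbf{Step 2: Interior bounds.} By \eqref{sigma}, $\Delta\omega\le k^2\omega/r^2$ in $\Omega$ and $\omega_\nu\le-ck\omega$ on $\Ob$. The maximum principle for profiles gives
\begin{equation}\label{inner}
|w|\le(M+CD)\omega\quad\text{in }\Omega.
\end{equation}
By Lemma \ref{lem:edge}(b) and \eqref{gain}, $\ell|\nabla w|_k\le Ck(M+D+k^{-1/3}P)\omega$. Since $N'=rw_\nu-G_1$, we deduce that $P\le C(M+D)$. In view of \eqref{gain}, it remains to prove $M\le CD$.

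\textbf{Step 3: The edge.} Apply Lemma \ref{lem:edge}(c) with \eqref{gain} and \eqref{inner}. On the ball in that lemma, $\omega/\omega(0)\le1+C\epsilon_0+C/k$, where $\omega(0)$ is the value at the edge. For small $\epsilon_0$ there is thus a $\mu_1<1$, independent of $k$, with
\begin{equation}\label{w0}
|w(0)|\le(\mu_1M+CD)\omega(0).
\end{equation}

\textbf{Step 4: The near zone.} Let $s\le s_k:=2k^{100}$. Then $\jx^\delta\le Ck^{1/10}$. For $|a|\le2$, it follows that $(\log(\jx^a\omega))'\ge ck\jx^{-1-\delta}$. Hence $\omega$ is increasing, and
\[
\int_0^s\jx^{a-1-\delta}\omega\le Ck^{-1}\jx^a\omega.
\]
We integrate $w'=\kappa N/r+h$, using \eqref{gain} and $k^{-1/3}\jx^{2\delta}\le Ck^{-2/15}$. This gives
\begin{equation}\label{near}
|w(s)|\le|w(0)|+C(D+k^{-2/15}M)\omega(s).
\end{equation}

\textbf{Step 5: The far zone.} Let $s\ge s_k$, so that $k\le x^\iota$. The weight $\omega$ varies by a bounded factor on the cylinder in Lemma \ref{lem:slender}. That lemma and the bounds on the data give
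\[
|N'+kw|+s|w'-\kappa N/r|\le C(D+s^{-1/10}M)\omega.
\]
The ratio $\omega(0)/\omega(s_k)$ is exponentially small in $k$. So \eqref{gain}, \eqref{w0} and \eqref{near} give
\[
|w|+\frac{|N|}{\sqrt k\,s}\le C(D+k^{-2/15}M)\omega\quad\text{at }s=s_k.
\]
Since $e^{-k\sigma}$ increases along $\Gamma$, Lemma \ref{lem:ode} with $\gamma\in(\beta,1/2)$ extends this bound to all $s\ge s_k$.

Combining the two zones, $M\le(\mu_1+Ck^{-2/15})M+CD$. Hence $M\le CD$ for large $k$.
\end{proof}

\subsection{Interior sources}
Let $\mathcal T=\{X:\dist(X,\Sigma)\le\ell_0(X)\}$.
\begin{lemma}\label{lem:source}
Let $0<\gamma<1$, and let $F$ be a vector field on $\overline\Omega$ of mode $k$, supported in $\mathcal T$. The decaying solution of $\dv(\nabla w+F)=0$ with $w|_\Sigma=0$ satisfies
\[
\|w\|_{k,-\gamma}+\|\ell\nabla w\|_{k,-\gamma}\le C\|\ell F\|_{k,-\gamma},
\]
with $C$ independent of $k$.
\end{lemma}
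\begin{proof}
The cross-sections of $\mathcal T$ have area $O(R^2)$, so
\[
\int_{\mathcal T}\frac{\langle X_1\rangle^{-\gamma}\,dX_1}{\ell(X_1)|X-X_1|^2}\le C\jx^{-\gamma}.
\]
This bounds the Newtonian potential of $\dv F$. We correct its boundary values using the barrier $\jx^{-\gamma}$, and Schauder estimates give the result for each fixed $k$. For $k\gg\Lambda\gg1$, the Schauder estimate on $B=B(X,\Lambda\ell_k)$ reads
\[
|\ell\nabla w|_k(X)\le C\Lambda^{-1}\sup_Bk|w|+C_\Lambda\sup_B|\ell F|_k.
\]
Here $k|w|=|\partial_\theta w|\le\ell|\nabla w|$. If $\epsilon_0\Lambda$ is small, the weight varies by a factor at most $2$ on $B$. For a fixed large $\Lambda$ the first term is therefore absorbed.
\end{proof}

\section{The kernel of the linearized problem}\label{sec:res}
\subsection{The axially symmetric mode}
The next lemma is an infinitesimal version of Gilbarg's uniqueness theorem \cite{Gi}.
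\begin{lemma}\label{lem:zero}
Let $w\in C^1(\overline\Omega)$ and $N$ be an axially symmetric solution of \eqref{hom}. Suppose that $\nabla w\to0$ at infinity and that $N/r^2$ has a finite limit. Then $N=0$ and $w$ is constant.
\end{lemma}
\begin{proof}
By \eqref{conj}, the stream function $\Psi$ of $w$ vanishes on $\Ob$. On $\Gamma$ it satisfies $\Psi=-N$ and
\begin{equation}\label{robin}
\Psi_\nu+\kappa\Psi=0.
\end{equation}
Dilating and translating the reference flow shows that $\Psi_+=X\cdot\nabla\psi-2\psi-a\psi_x$ is also a stream function satisfying \eqref{robin}. On $\Sigma$ it equals $r|\nabla\phi|(X\cdot\nu+a\sin\vartheta)$, and $X\cdot\nu\sim r/2$ by \eqref{far}. So for large $a$ we have $\Psi_+\ge0$ on $\Ob$ and $\Psi_+>0$ on $\overline\Gamma$. By Lemma \ref{lem:far}, $\partial_r\Psi_+/r\to0$ at infinity.

The ratio $\Psi/\Psi_+$ vanishes at the edge and has a limit along $\Gamma$. After a change of sign, this limit is nonnegative. Suppose that the ratio has a negative minimum $-b$ on $\Gamma$. By Lemma \ref{lem:PL}, $\Psi+b\Psi_+\ge0$ in $\Omega$. This function is positive at the edge, and by \eqref{robin} it vanishes with its normal derivative at the minimum point. This contradicts Hopf's lemma.

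Hence $\Psi\ge0$ on $\Sigma$, and so in $\Omega$. At the edge, $\Psi=0$ and $\Psi_\nu=\lim\kappa N=0$. Hopf's lemma gives $\Psi\equiv0$.
\end{proof}

\subsection{Removing resonance by a rim}
\begin{theorem}\label{thm:rim}
For each $k\ge1$, the set of $t>0$ such that $k$ is resonant for $Z_t$ is bounded and has no accumulation point in $(0,\infty)$.
\end{theorem}
\begin{proof}
Take $\beta=1/4$. Constants may depend on $k$.

\textbf{Step 1: Long rims.} Suppose that there are resonant solutions $(w,N)$ for a sequence $t\to\infty$. Normalize them by $\sup_{s\ge t}(s/t)^\beta|w|=1$. The maximum principle gives
\[
M_0:=\sup_\Omega|w|=\sup_{s\ge t}|w|\le1,\qquad|w|\le C(t/\jx)^\beta.
\]
Let $P=\sup_{s\ge t}(s/t)^\beta|N'|$. Since $N(t)=0$, we have $|w'|_k\le CPs^{-1}(t/s)^\beta$. Lemma \ref{lem:edge}(b) gives $P\le C+Ct^{-1/3}P$, so $P\le C$. By Lemma \ref{lem:edge}(c),
\begin{equation}\label{long}
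|w(t)|\le\mu M_0+o(1).
\end{equation}
For $s\ge t+2t^{3/4}$, Lemma \ref{lem:slender} gives $|N'+kw|\le o(1)(t/s)^\beta$. On the remaining short interval, $|N'+kw|\le C$. Let $(\bar w,\bar N)$ solve
\[
\bar w'=\kappa\bar N/r,\qquad\bar N'=-k\bar w,\qquad(\bar w,\bar N)(t)=(w(t),0).
\]
By Lemma \ref{lem:ode}, $|w-\bar w|\le o(1)(t/s)^\beta$ and $|\bar w|\le C|w(t)|(t/s)^\beta$.

The energy $\bar w^2+\kappa\bar N^2/(kr)$ is nonincreasing, because $\kappa/r$ decreases for large $s$. Hence $M_0\le|w(t)|+o(1)$, and \eqref{long} forces $w(t)\to0$. This contradicts the normalization.

\textbf{Step 2: Analytic dependence.} Fix $t_0>0$, and use the spaces of $Z_{t_0}$. Near $s=t_0$ the meridian is analytic, and so are its normal coordinates $(s,b)$. Let $\chi$ be a cutoff with small support, equal to $1$ near $(t_0,0)$. The maps $(s,b)\mapsto(s+\tau\chi(s,b),b)$ define axially symmetric diffeomorphisms of $\overline\Omega$. They depend analytically on $\tau$ in $C^3$ and move the edge to $t_0+\tau$. The pull-back of \eqref{hom} for $Z_{t_0+\tau}$ is
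\[
\dv(A_\tau\nabla w)=0,\qquad A_\tau\nabla w\cdot\nu=N'/r\text{ on }\Sigma,\qquad w'=a_\tau N\text{ for }s>t_0,
\]
with $N=0$ for $s\le t_0$. Here $A_\tau-I$ and $a_\tau-\kappa/r$ have compact support, are analytic in $\tau$, and vanish at $\tau=0$.

By Lemma \ref{lem:source} and a Neumann series, a solution of the first equation is determined, analytically in $\tau$, by the harmonic function with the same trace on $\Sigma$. The boundary conditions thus define an analytic family of operators on $E_k$ that equals $L_k$ at $\tau=0$. Since $L_k$ is Fredholm of index zero, the resonant values near $t_0$ are the zeros of a finite determinant that is analytic in $\tau$.

The accumulation points of the resonant set therefore form an open and closed subset of $(0,\infty)$. By Step 1, this subset is empty.
\end{proof}

\section{Existence of three-dimensional cavity flows}\label{sec:ex}
\subsection{Function spaces}
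Take $\epsilon_0$ so small that $\sigma\le\sigma_0/2$. For a tensor field $v$ with modes $v_k$, set
\[
\|v\|_a=\sum_{k\in\mathbb Z}(1+|k|)^\alpha\|v_k\|_{k,a},
\]
and let $\A_a$ be the corresponding Banach space. Then
\begin{equation}\label{alg}
\|uv\|_{a+b}\le C\|u\|_a\|v\|_b.
\end{equation}
Indeed, with $j=\max\{|k|,|l|\}$ we have $|u_kv_l|_j\le C|u_k|_k|v_l|_l$. Passing from the scale $\ell_j$ to $\ell_{k+l}$ costs a factor $C(1+j)^\alpha/(1+|k+l|)^\alpha$. Finally, $|k+l|\sigma\le(|k|+|l|)\sigma$.

Let $\mathcal X$ consist of the real pairs $U=(w,N)$, with $N\in C^1(\Sigma)$ vanishing on $\Ob$, for which
\[
\|w\|_{-\beta}+\|\ell\nabla w\|_{-\beta}+\|w'|_\Gamma\|_{-1-\beta}+\|N'\|_{-\beta}+\|\partial_\theta N\|_{1-\beta+\iota}<\infty.
\]
Integration in $s$ shows that also $N\in\A_{1-\beta}$. Let $\mathcal Y$ consist of the real triples $\mathbf y=(F,G,h)$, with $F$ supported in $\mathcal T$, for which
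\[
\|\ell F\|_{-\beta-\iota}+\|\ell G\|_{-\beta-\iota}+\|h\|_{-1-\beta-\iota}<\infty.
\]
The linear problem with data $\mathbf y$ is
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\dv(\nabla w+F)=0&&\text{in }\Omega,\\
&(\nabla w+F)\cdot\nu-N'/r=G&&\text{on }\Sigma,\\
&w'-\kappa N/r=h&&\text{on }\Gamma.
\end{aligned}\right.
\end{equation}

\subsection{Reduction to a fixed domain}
We look for the new flow in a domain $T(\Omega)$, with potential $\Phi\circ T^{-1}$. Put $A=\det(DT)\,DT^{-1}DT^{-\top}$. On $\Gamma$, let the subscripts $1,2$ denote $\partial_s$ and $r^{-1}\partial_\theta$, and let $\mathsf g_{ij}=T_i\cdot T_j$. Define
\[
\mathbf m=A\nabla\Phi,\qquad\mathcal B=\det\mathsf g\,(\mathsf g^{ij}\Phi_i\Phi_j-1).
\]
The first three lines of \eqref{main} become
\begin{equation}\label{pulled}
\dv\mathbf m=0\text{ in }\Omega,\qquad\mathbf m\cdot\nu=0\text{ on }\Sigma,\qquad\mathcal B=0\text{ on }\Gamma.
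\end{equation}

Consider a variation $(Y,\dot\Phi)$ of $(T,\Phi)=(\mathrm{id},\phi)$ with $Y=0$ on $\Ob$. We use Alinhac's good unknown \cite{A}, $w=\dot\Phi-Y\cdot\nabla\phi$, and put $N=rY\cdot\nu$. We have $\dot A=(\dv Y)I-DY-DY^\top$, and $(\nabla\phi)'=-\kappa\nu$ on $\Gamma$. It follows that
\begin{equation}\label{variation}
\dot{\mathbf m}=\nabla w+\curl(\nabla\phi\times Y),\qquad\dot{\mathbf m}\cdot\nu=w_\nu-\frac{N'}r,\qquad\dot{\mathcal B}=2\Big(w'-\frac\kappa rN\Big).
\end{equation}
This is the system \eqref{hom}.

Fix a smooth axially symmetric field $\n$ with $\n\cdot\nu\ge c>0$ on $\Sigma$, interpolating between $-e_1$ near $\Ob$ and the radial unit vector for large $x$. Fix an axially symmetric cutoff $\chi$, compactly supported in $\mathcal T$ and equal to $1$ near $\Ob$. Identify $\mathbb D$ with $\Ob$ through $Z$. Let $\mathcal E$ be a bounded $C^{1,\alpha}$ extension operator from $\Ob$ to fields supported in $\operatorname{supp}\chi$, commuting with rotations. Given $U\in\mathcal X$, $\tau\in\R$ and an obstacle $\widetilde Z$, set
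\begin{equation}\label{ansatz}
\begin{gathered}
T=\mathrm{id}+Y^0+\zeta\n,\qquad\Phi=\phi+w+\zeta\n\cdot\nabla\phi,\\
Y^0=\tau\chi X+(1+\tau)\mathcal E(\widetilde Z-Z).
\end{gathered}
\end{equation}
Here $\zeta$ is the extension of $N/(r\,\n\cdot\nu)$ defined in Appendix \ref{app:non}. Note that $T\circ Z=(1+\tau)\widetilde Z$. The dilation $\tau$ will compensate for the index $-1$ of $L_0$.

\begin{lemma}\label{lem:non}
There is a real analytic map $\mathcal Q$ from a neighborhood of $(0,0,Z)$ in $\mathcal X\times\R\times\mathcal D_{\sigma_0}$ to $\mathcal Y$ such that \eqref{pulled} is equivalent to \eqref{lin} with data $\mathcal Q(U,\tau,\widetilde Z)$. It commutes with rotations, and both $\mathcal Q$ and $D_U\mathcal Q$ vanish at $(0,0,Z)$. In this neighborhood, $T$ is a $C^{1,\alpha}$ diffeomorphism of $\R^3$.
\end{lemma}
The proof is in Appendix \ref{app:non}. Put $\mathbf z=\partial_\tau\mathcal Q(0,0,Z)$, which has mode $0$.

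\begin{lemma}\label{lem:inverse}
Suppose that no integer is resonant. For each $\mathbf y\in\mathcal Y$ there is a unique $(U,\tau)=:\mathcal S\mathbf y\in\mathcal X\times\R$ such that $U$ solves \eqref{lin} with data $\mathbf y+\tau\mathbf z$. The operator $\mathcal S$ is bounded. In general, the same holds on the subspaces spanned by the non-resonant modes, including the mode $0$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:source} reduces \eqref{lin} to the case $F=0$, and then to $L_kU_k=(G_k,rG_k,h_k)$. Since $G$ is continuous across the edge, every solution has $N_k'(0)=0$. So $N_k$ extends by zero to a $C^{1,\alpha}$ function on $\Sigma$. For non-resonant $|k|\ge1$, the operator $L_k$ is injective, hence invertible by Theorem \ref{thm:fred}. Theorem \ref{thm:unif} allows us to sum over $k$.

For $k=0$, the unknown $\tau$ raises the index to zero, so it suffices to prove uniqueness. Let $U$ be axially symmetric and solve \eqref{lin} with data $\tau\mathbf z$. Then $(Y,\dot\Phi)=(\tau\chi X+\zeta\n,\ w+\zeta\n\cdot\nabla\phi)$ solves the linearization of \eqref{pulled}. So does the infinitesimal dilation $\tau(X,\phi)$. Their difference fixes $\Ob$, and by \eqref{variation} the pair
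\[
\hat w=w+\tau\big((1-\chi)X\cdot\nabla\phi-\phi\big),\qquad\hat N=N-\tau(1-\chi)rX\cdot\nu
\]
solves \eqref{hom}. By Lemma \ref{lem:far}, $\nabla\hat w\to0$ and $\hat N/r^2\to-\tau/2$. Lemma \ref{lem:zero} gives $\tau=0$, and then $U=0$.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{thm:second}]
Part (a) follows from Theorem \ref{thm:unif}. For (b) and (c), choose $\beta>1/2-\eps$.

\textbf{Step 1: Part (b).} Restrict all spaces to the modes in $m\mathbb Z$. By Lemmas \ref{lem:non} and \ref{lem:inverse}, \eqref{pulled} is equivalent to
\[
(U,\tau)=\mathcal S\big(\mathcal Q(U,\tau,\widetilde Z)-\tau\mathbf z\big).
\]
At $(0,0,Z)$, the right-hand side vanishes together with its derivative in $(U,\tau)$. The implicit function theorem gives a unique small solution, analytic in $\widetilde Z$.

The function $\Phi\circ T^{-1}$ is $C^{1,\alpha}$ up to the boundary of $T(\Omega)$ and satisfies the first three lines of \eqref{main}. Its gradient tends to $e_1$ by \eqref{vdef}. So it is a cavity flow past $(1+\tau)\widetilde Z$. For large $x$ its free surface is $r=R(x)+\zeta$, and
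\[
|\zeta|\le C|N|/R\le Cx^{1-\beta}/R=O(x^\eps).
\]
Dilating by $\lambda=1/(1+\tau)$ gives a flow past $\widetilde Z$ satisfying \eqref{growth}.

\textbf{Step 2: Finite-dimensional reduction.} Let $\mathcal K\subset\mathcal X$ consist of the real elements of $\bigoplus_{k\ne0}\ker L_k$. It is a finite-dimensional representation of the circle with no nonzero fixed vector. By Theorem \ref{thm:fred}, the data of mode $k\neq0$ for which \eqref{lin} is solvable form a closed subspace of codimension at most $\dim\ker L_k$. Choose complements mode by mode. This gives bounded linear maps $\mathcal P:\mathcal Y\to\mathcal K$ and $\mathcal S:\mathcal Y\to\mathcal X\times\R$, commuting with rotations, such that $\mathcal S\mathbf y$ solves the problem of Lemma \ref{lem:inverse} whenever $\mathcal P\mathbf y=0$.

For small $a\in\mathcal K$, solve $(U,\tau)=(a,0)+\mathcal S(\mathcal Q-\tau\mathbf z)$ as in Step 1. Put $\mathbf b(a,\widetilde Z)=\mathcal P(\mathcal Q-\tau\mathbf z)$. Each zero of $\mathbf b$ gives a cavity flow past $\widetilde Z$, and $\mathbf b(\cdot,Z)$ commutes with rotations.

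\textbf{Step 3: Part (c).} We may assume that $\mathcal K\ne0$. Suppose first that $\mathbf b(\cdot,Z)$ has nonzero zeros $a$ tending to $0$. The corresponding flows converge to the reference flow. If one of them were axially symmetric, then $N$ would be invariant under rotations, since $\n$ is transversal. Then $w$ and $a$ would be invariant too, which is impossible.

Otherwise, $\mathbf b(\cdot,Z)\ne0$ on a small invariant sphere in $\mathcal K$. For a large prime $p$, the rotations by multiples of $2\pi/p$ act freely on this sphere. A self-map of a sphere that commutes with a free linear $\mathbb Z_p$-action has degree $1$ modulo $p$; see \cite{IV}. So $\mathbf b(\cdot,Z)$ has nonzero Brouwer degree, and $\mathbf b(\cdot,\widetilde Z)$ has a zero for all $\widetilde Z$ near $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:rim}, $Z_t$ has no resonant integer when $t$ lies outside a countable set. For such $t$, apply Theorem \ref{thm:second}(b) to $Z_t$ with $m=1$. Since $f$ is locally $C^{1,1/3}$, we have $Z_t\to Z$ in $\mathcal D_{\sigma_0}$ as $t\to0$. This gives the last assertion.
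\end{proof}

\appendix
\section{ODE analysis}\label{app:ode}
\begin{lemma}\label{lem:ode}
For $0<\gamma<1/2$ there are $s_*$ and $C$, independent of the integer $k\ge1$, with the following property. Suppose that $w'=\kappa N/r+h_1$ and $N'=-kw+h_2$ for $s\ge s_1\ge s_*$. Then $J=|w|+|N|/(\sqrt k\,s)$ satisfies
\[
J(s)\le C\Big(\frac{s_1}s\Big)^\gamma J(s_1)+C\int_{s_1}^s\Big(\frac ts\Big)^\gamma\Big(|h_1(t)|+\frac{|h_2(t)|}t\Big)dt.
\]
\end{lemma}
\begin{proof}
By Duhamel's formula we may take $h_1=h_2=0$. Let $n=(\kappa/(kr))^{1/2}N$, and let a dot denote $s\partial_s$. Then
\[
\dot w=\tfrac12a\sqrt k\,n,\qquad\dot n=-\tfrac12a\sqrt k\,w-bn,
\]
where $a=2s\sqrt{\kappa/r}$ and $b=-\frac s2(\log(\kappa/r))'$ tend to $1$ by \eqref{far}. For $k\ge2$, the form $E=w^2+n^2+2wn/\sqrt k$ is uniformly comparable to $J^2$, and
\[
\dot E=a(n^2-w^2)-2bn^2-2bwn/\sqrt k=-(1+o(1))E
\]
uniformly in $k$. For $k=1$, the coefficient matrix converges to a matrix with the double eigenvalue $-1/2$. In both cases solutions decay at the rate $(s_1/s)^\gamma$.
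\end{proof}

\section{Local elliptic estimates}\label{app:ell}
\subsection{The edge}
The first lemma is classical; its proof uses the Keldysh-Sedov formula \cite{M}.
\begin{lemma}\label{lem:flat}
Let $0<\gamma<1/2$. Let $W\in H^1\cap L^\infty$ on the upper unit half-disk of the $\varpi$-plane, with $\Delta W\in L^\infty$. Suppose that $W$ has $C^{1,\gamma}$ Dirichlet data on $[0,1]$ and $C^\gamma$ Neumann data on $[-1,0]$. Then there is a number $K$ such that $W-K\operatorname{Im}\sqrt\varpi$ is $C^{1,\gamma}$ on the half-disk of radius $1/2$. Its norm and $|K|$ are controlled by $\|W\|_\infty$ and the norms of the data.
\end{lemma}
\begin{proof}
Subtract a $C^{1,\gamma}$ solution of a Neumann problem and an affine function of $\operatorname{Re}\varpi$. We may then assume that $W$ is harmonic, that the Neumann data vanish, and that the Dirichlet data $v$ satisfy $v(0)=v'(0)=0$. Put
\[
H(\varpi)=\frac{\sqrt\varpi}{\pi i}\int_0^1\frac{v'(t)\,dt}{\sqrt t\,(t-\varpi)}.
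\]
This function is real on $(-1,0)$ and has real part $v'$ on $(0,1)$. Since $\gamma<1/2$, Privalov's theorem on dyadic annuli gives $|H|\le C|\varpi|^\gamma$ and $H\in C^\gamma$ for $|\varpi|\le3/4$. The function $W-\operatorname{Re}\int_0^\varpi H$ has homogeneous data. By reflection in the variable $\sqrt\varpi$, it is a convergent series in $\operatorname{Im}\varpi^{j+1/2}$, $j\ge0$.
\end{proof}

In the next lemma, $w'$ is taken on $\Gamma$ and $w_\nu$ on $\Ob$. The constants are independent of $k$. They remain the same if $\Ob$ is enlarged by a rim of any width.
\begin{lemma}\label{lem:edge}
Let $w$ be a harmonic function of mode $k$, locally in $H^1\cap L^\infty$, whose boundary data $w'$ and $w_\nu$ are $C^\alpha$.
\begin{itemize}
\item[(a)] There is a linear functional $K(w)$, controlled by $\sup|w|$ and the data near the edge, with the following property. If $K=0$, then $w$ is $C^{1,\alpha}$ up to the edge. Otherwise $\nabla w$ is unbounded there.
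\item[(b)] If $K=0$, then for every $X\in\overline\Omega$,
\[
\ell_k|\nabla w|_k(X)\le C\sup_{B(X,2\ell_k)}\big(|w|+\ell_k|w'|_k+\ell_k|w_\nu|_k\big).
\]
\item[(c)] There is $\mu<1$ such that, if $K=0$, $k\ne0$ and $X$ is on the edge,
\[
|w(X)|\le\mu\sup_{B(X,\ell_k)}|w|+C\ell_k\big(|w'|_k+|w_\nu|_k\big)(X).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Away from the edge, (b) is the usual Schauder estimate. Near the edge, $W=\sqrt r\,w$ solves $W_{xx}+W_{rr}=(k^2-\frac14)W/r^2$. Rescale by $\ell_k$ and flatten the boundary conformally. By the Kellogg-Warschawski theorem \cite{Po}, the map and its inverse are uniformly $C^{1,1/3}$. The new Laplacian is bounded by $C|W|$. The new boundary data involve $W$ itself, which is H\"older continuous by De Giorgi's theorem. Lemma \ref{lem:flat} with a small exponent gives $W\in C^{1/2}$. A second application, with exponent $\alpha$, gives (a) and (b).

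Suppose that (c) fails. Then there is a sequence of rescaled profiles with $|w|\le1$, whose values at the edge tend to $1$ and whose data tend to zero. By the estimate just proved, a subsequence converges in $C^1$ near the edge. The limit solves $\dv(a\nabla w)=Vw$ in a $C^{1,\alpha}$ domain, with smooth positive $a$ and $V$. Here $V>0$ because $|k|\ell_k/r$ is bounded below. The limit attains its maximum $1$ at the edge, where its gradient vanishes. This contradicts Hopf's lemma.
\end{proof}

\subsection{The slender part of the cavity}
The next lemma uses only Lemma \ref{lem:reg}, the first limit in \eqref{far}, and $\vartheta\prec x^{-1/2}$. It is therefore available in Steps 3 and 4 of the proof of Lemma \ref{lem:far}.
\begin{lemma}\label{lem:slender}
Let $X_0\in\Gamma$ have large abscissa $x_0$. Let $L=x_0^{3/4}$ and $0\le k\le x_0^{1/100}$. Let $w$ be harmonic of mode $k$ in $\Omega\cap\{|x-x_0|<L,\ r<L\}$. Suppose that in this set $|w|\le M$, and $|w'|_k\le Mx_0^{-7/8}$ on $\Gamma$. Then
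\[
|rw_\nu+kw|(X_0)\le\begin{cases}CMx_0^{-1/10},&k\ge1,\\ CM/\log x_0,&k=0.\end{cases}
\]
\end{lemma}
\begin{proof}
Let $R_0=R(x_0)$ and $v=w-w(X_0)(R_0/r)^k$. This profile solves the same equation as $w$. On $\Gamma$ we have $r/R_0=1+O(x_0^{-1/4})$. So $|v|\le CMx_0^{-1/8}$ on $\Gamma$, and $|v|\le CM$ in the whole set. Put
\[
b=\frac{(x-x_0)^2-r^2}{L^2}+\begin{cases}2r/L,&k\ge1,\\[2pt]2\log(2r/R_0)/\log(2L/R_0),&k=0.\end{cases}
\]
Then $b\ge0$ and $\Delta b\le k^2b/r^2$. Also $b\ge1$ where $r=L$ or $|x-x_0|=L$. Hence $|v|\le CM(x_0^{-1/8}+b)$. In $B(X_0,2\ell_0)$ this is at most $CMx_0^{-1/8}$ if $k\ge1$, and at most $CM/\log x_0$ if $k=0$. Moreover $r|v'|_k\le CMx_0^{-1/3}$. The Schauder estimate at scale $\ell_k$ gives
\[
r|\nabla v|(X_0)\le C(1+k)\sup_{B(X_0,2\ell_0)}|v|+CMx_0^{-1/3}.
\]
At $X_0$ we have $rw_\nu+kw=rv_\nu+k(1-\cos\vartheta)w$, and the lemma follows.
\end{proof}

\section{The nonlinear terms}\label{app:non}
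\begin{proof}[Proof of Lemma \ref{lem:non}]
Put $\beta_1=\beta-2\iota$. Below, $\eps>0$ is arbitrarily small, so that $2\beta_1-\eps>\beta+\iota$. By Lemma \ref{lem:far}, $\ell^{\pm1}\in\A_{\pm1/2+\eps}$ and $\ell\nabla(\phi-x)\in\A_\eps$ on $\mathcal T\cap\overline\Omega$.

\textbf{Step 1: Products near the edge.} Let $\eta$ have mode $k$ and vanish on $\Ob$. Work in a bounded region, with $d=\dist(X,\Ob)$. Normalize $\eta$ so that $|\eta|_k/\ell_k+|\nabla\eta|_k\le1$ near a given point. Then $|\eta|\le C\min\{d,\ell_k\}$, and \eqref{edge} gives
\[
|\eta\nabla^2\phi|\le C\min\{d,\ell_k\}^{1/3},\qquad|\nabla(\eta\nabla^2\phi)|\le Cd^{-2/3}.
\]
Hence $|\eta\nabla^2\phi|_k\le C$. So multiplication by $\nabla\phi$ preserves these weighted $C^{1,\alpha}$ bounds, uniformly in $k$. On $\Sigma$ the same holds for multiplication by $1/(\n\cdot\nu)$.

\textbf{Step 2: The extension.} Each point near $\Sigma$ is reached from a unique $X_*\in\Sigma$ by following $\n$ for a time $b$ of either sign. The coordinates $(X_*,b)$ are uniformly $C^{1,\alpha}$ at scale $\ell$. Extend the modes of $\zeta=N/(r\,\n\cdot\nu)$ by
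\[
\zeta_k(X)=\zeta_k(X_*)\,\chi_1\big((1+|k|)b/r(X_*)\big),
\]
where $\chi_1$ is a cutoff with small support and $\chi_1(0)=1$. Then $\zeta$ is supported in $\mathcal T$, and the linear maps
\[
U\mapsto\zeta/\ell,\ \nabla\zeta\in\A_{-\beta_1},\qquad U\mapsto\zeta'\in\A_{-1/2-\beta_1}
\]
are bounded. The fields $Y^0$ and $\nabla Y^0$ lie in every $\A_a$, because they have compact support and $\sigma\le\sigma_0/2$. In particular $DT-I$ is uniformly small on $\R^3$, so $T$ is a diffeomorphism.

\textbf{Step 3: The mass flux.} Let $T^1,T^2,T^3$ be the Cartesian components of $T$. By \eqref{ansatz} and Step 1,
\begin{equation}\label{vdef}
\begin{gathered}
\Phi-T^1=\phi-x+v,\qquad\ell\nabla v\in\A_{-\beta_1+\eps},\\
v=w+\zeta\n\cdot(\nabla\phi-e_1)-Y^0\cdot e_1.
\end{gathered}
\end{equation}
The field $A\nabla T^1=\nabla T^2\times\nabla T^3$ is divergence free. Subtract from it $e_1$ and its first variation in the direction $\zeta\n$. The result is a divergence-free field $\mathbf p$. Let $\dot A$ be the first variation of $A$ in the same direction. By \eqref{variation},
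\begin{gather*}
\mathbf m=\nabla\phi+\nabla w+\curl(\nabla\phi\times\zeta\n)+F+\mathbf p,\\
F:=(A-I-\dot A)\nabla(\phi-x)+(A-I)\nabla v-\nabla(Y^0\cdot e_1).
\end{gather*}
So the first two equations in \eqref{pulled} are those in \eqref{lin}, with this $F$ and $G=-\mathbf p\cdot\nu$.

The field $F$ is supported in $\mathcal T$. The matrix $A$ is a convergent power series in $DT-I$, so \eqref{alg} gives $\ell F\in\A_{-2\beta_1+\eps}$. For large $x$ we have $\mathbf p=\zeta\nabla\zeta\times\nabla\theta$, whose normal component is $\pm\zeta\zeta'/r$. Hence $\ell G\in\A_{-2\beta_1+\eps}$.

\textbf{Step 4: The Bernoulli condition.} Put $h=w'-\kappa N/r-\mathcal B/2$. We have
\[
\mathcal B=\mathsf g_{22}(\Phi_1^2-\mathsf g_{11})-2\mathsf g_{12}\Phi_1\Phi_2+\mathsf g_{11}\Phi_2^2+\mathsf g_{12}^2.
\]
On bounded sets this is a polynomial in elements of $\A_0$, by Step 1. For large $x$,
\begin{align*}
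\Phi_1-1&=w'+(\zeta\sin\vartheta)',&\mathsf g_{11}-1&=2\zeta'\sin\vartheta+\zeta'^2,\\
\Phi_2&=(w+\zeta\sin\vartheta)_\theta/r,&\mathsf g_{12}&=(\sin\vartheta+\zeta')\zeta_\theta/r,
\end{align*}
and $\mathsf g_{22}=(1+\zeta/r)^2+\zeta_\theta^2/r^2$. The quantities in the first row lie in $\A_{-1-\beta_1+\eps}$, those in the second row lie in $\A_{-1/2-\beta_1+\eps}$, and $\mathsf g_{22}-1\in\A_{-\beta_1}$. By \eqref{variation}, the terms of $h$ that are linear in $U$ cancel there. Every remaining term lies in $\A_{-1-2\beta_1+\eps}$.

Thus $\mathcal Q=(F,G,h)$ takes values in $\mathcal Y$. It is built from bounded linear maps, products and a convergent power series, all commuting with rotations. It is therefore analytic and equivariant. When $Y^0=0$, it is $O(\|U\|_{\mathcal X}^2)$.
\end{proof}

\end{document}
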